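# The singular set of a mass-minimizing current in a Hilbert space is rectifiable

Claude

*Autonomous unpublished manuscript*

> *Now, here, you see, it takes all the running you can do, to keep in the same place.*
> L. Carroll, *Through the Looking-Glass*

## Introduction

The integral currents of Federer and Fleming solve Plateau's problem in Euclidean space. Ambrosio and Kirchheim [AK1] carried the theory over to metric spaces, and the problem has solutions in every Hilbert space [AK1, AS]. Minimizers in infinite dimension occur in Song's spherical Plateau problem [So]. They also occur in complex geometry, where Mongodi [M] studied positive closed rectifiable currents in Hilbert spaces and related them to analytic sets. Such a current is a very special minimizer. This paper describes the singularities of an arbitrary one.

### Where the map ends

In $\mathbb R^n$, the singular set of an $m$-dimensional minimizer has dimension at most $m-2$, by Almgren's theorem [Al, DS1]. Its rectifiability was proved forty years later by De Lellis, Minter and Skorobogatova [DSk, DMS] and by Krummel and Wickramasekera [KW], after the work of Naber and Valtorta [NV]. A codimension-one bound has recently been announced for all stationary integral varifolds [OA].

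All these results are set in a finite-dimensional ambient space. In a Hilbert space, the best published result we know is that of Ambrosio, De Lellis and Schmidt [ADS]: the regular set is open and dense in the support. This leaves open even whether the singular set has measure zero.

### Off the map

Let $H$ be a real Hilbert space, $\Omega\subset H$ an open set and $m\ge2$. Let $T$ be an integer rectifiable metric $m$-current with no boundary in $\Omega$. We say that $T$ is *minimizing* if $\mathbf M(T)\le\mathbf M(T+Z)$ for every integer rectifiable cycle $Z$ supported in a closed ball contained in $\Omega$.

A point of $\operatorname{spt}T\cap\Omega$ is *regular* if, near it, $T$ is an integer multiple of a smooth $m$-dimensional submanifold. The other points form $\operatorname{Sing}T$.

A set is *$k$-rectifiable* if countably many Lipschitz images of subsets of $\mathbb R^k$ cover it up to an $\mathcal H^k$-null set. A *$k$-piece* is a $k$-rectifiable set which, for some $C$ and all $\rho\in(0,1)$, can be covered by $C\rho^{-k}$ balls of radius $\rho$.

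**Theorem A.** *If $T$ is minimizing, then $\operatorname{Sing}T$ is a countable union of $(m-2)$-pieces. In particular it is $(m-2)$-rectifiable, and it is countable if $m=2$.*

The example $\{zw=0\}\times\mathbb R^{m-2}$ shows that $m-2$ is optimal.

Call a point $x\in\operatorname{spt}T\cap\Omega$ *conical* if there is no $\eta>0$ such that
$$\inf_\pi\ r^{-m-2}\int_{B_r(x)}\operatorname{dist}(z,x+\pi)^2\,d\|T\|=O(r^\eta),$$
where $\pi$ ranges over the $m$-planes. Let $\Theta$ be the density of $T$.

**Theorem B.** *Every conical point $x$ has a neighbourhood in which $\{\Theta\ge\Theta(x)\}$ is an $(m-2)$-piece.*

We have not found Theorem B in the literature even for $\mathbb R^n$. The closest statement we know is in [CS], and concerns flat singular points.

### Two ways of being singular

We follow the scheme of [NV, DMSV]: a monotone quantity controls the distance of the singular set from $(m-2)$-planes. No center manifold is constructed, and no result of the higher-codimension regularity theory is assumed.

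At conical points we use a frequency function relative to planes, as in [KW]. Its errors need not be summable there. The main new observation is that they become summable once the frequency is truncated from below by a power of the density excess. At the scales where the truncation acts, the ordinary monotonicity formula is already sufficient.

At the other points we measure the distance from the best smooth minimal surface at each scale. This idea is due to Brena, De Lellis and Franceschini [BDF]. We show that this distance is almost log-convex and vanishes to finite order at singular points. For one fixed minimal surface in $\mathbb R^n$, unique continuation was proved in [BD].

### Itinerary

Section 1 collects the basic notions. Section 2 proves an approximation theorem whose constants do not depend on $H$. Sections 3 and 4 treat the two kinds of points. Section 5 concludes the proofs and gives two applications.

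## 1. Basic notions

We fix the notation and prove three lemmas: one on currents far from planes, one on multiple-valued maps, and a criterion for rectifiability.

### 1.1 Minimizing currents

We may take $H$ separable. We use the area and coarea formulas, slicing and the closure theorem from [AK1, AK2]. We also use the isoperimetric inequality [AK1, W1]: an integer rectifiable $(m-1)$-cycle $Z$ in a closed ball bounds an integer rectifiable current in that ball, of mass at most $C(m)\mathbf M(Z)^{m/(m-1)}$.

From now on $T$ is minimizing, hence stationary. We write $e^\top,e^\perp$ for the components of a vector tangent and normal to $T$. Let $\mu_{x,t}$ be the mass measure of the image of $T$ under $z\mapsto e^{-t}(z-x)$. Testing stationarity with the field $fz$ gives
$$\frac d{dt}\int f\,d\mu_{x,t}=-\int Df\cdot z^\perp\,d\mu_{x,t}.\tag{1.1}$$
The monotonicity formula and the mean value inequality are proved as in [Si, §17]. For $x\in\operatorname{spt}T$ and every affine plane $\pi$, they give
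$$\|T\|(B_r(x))\ge\omega_mr^m,\qquad \operatorname{dist}(x,\pi)^2\le Cr^{-m}\int_{B_r(x)}\operatorname{dist}(z,\pi)^2d\|T\|.\tag{1.2}$$

The theorems are local. So we assume that $\|T\|(B_r(x))\le\Lambda r^m$ for all balls in $\Omega$, and that all balls we use lie in $\Omega$. By (1.2) the support is locally totally bounded. Constants depend only on $m$ and $\Lambda$ unless we say otherwise.

Put $\chi=(1-|z|^2)_+^2$ and $\zeta=\frac16(1-|z|^2)_+^3$, so that $D\zeta=-\chi z$. Define
$$E(x,t)=\min_\pi\int\chi\operatorname{dist}(z,\pi)^2d\mu_{x,t},\qquad V(x,t)=\int\chi|z^\perp|^2d\mu_{x,t}=\frac d{dt}\int\zeta\,d\mu_{x,t},$$
where $\pi$ ranges over linear $m$-planes. The function $V(x,\cdot)$ is integrable at $-\infty$. If $|y|\le1/10$, then
$$\int_{B_{1/4}}|y^\perp|^2d\|T\|\le C\big(V(0,0)+V(y,0)\big).\tag{1.3}$$

We will use the following consequence of the spectral theorem. If a bounded nonnegative quadratic form $q$ exceeds $c$ at some unit vector of every $(m-1)$-dimensional subspace, then $q\ge c\operatorname{dist}(\cdot,L)^2$ for some subspace $L$ of dimension $m-2$.

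**Lemma 1.1.** *For every $\epsilon>0$ there is $c>0$ with the following property. Suppose $0\in\operatorname{spt}T$, $B_3\subset\Omega$, $E(0,0)\ge\epsilon$ and $V(0,0)\le c$. Then, for some $(m-2)$-dimensional subspace $L$,*
$$\int_{B_{1/4}}|e^\perp|^2d\|T\|\ge c\operatorname{dist}(e,L)^2\qquad\text{for all }e\in H.$$

**Proof:** Otherwise there are currents $T_k$ with $V\to0$, and $(m-1)$-dimensional subspaces $Y_k$ on whose unit spheres the integral tends to $0$.

By (1.2), $\operatorname{spt}T_k\cap B_{5/2}$ has $2^{-j}$-nets whose cardinalities are bounded independently of $k$. Apply the Gram–Schmidt process to a basis of $Y_k$ followed by these nets. This gives linear isometries into $\ell^2$ that send $Y_k$ to a fixed subspace $Y$, and the supports into a fixed compact set.

Now use the compactness theorem [AK1], the fact that weak convergence of bounded integral currents implies flat convergence [W2], and the usual comparison argument [Si, §34]. A subsequence converges in $B_2$, together with its mass measures, to a minimizer.

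By (1.1) and the identity $\int Df\cdot e\,d\|T_k\|=\int Df\cdot e^\perp d\|T_k\|$, the limit measure is a cone in $B_1$ and is invariant along $Y$. By the density bounds its support consists of finitely many half-planes bounded by $Y$. A corner between an incoming and an outgoing half-plane could be cut, so the limit is a multiple of a plane. Hence $E\to0$, a contradiction. $\Box$

### 1.2 Multiple-valued maps

Let $\mathcal A_Q(H)$ be the space of unordered $Q$-tuples, with the usual metric $\mathcal G$. A Lipschitz map $w$ from a domain of $\mathbb R^m$ to $\mathcal A_Q(H)$ has Lipschitz selections $w_i$ on the sets of a countable Borel partition. Expressions such as $|\nabla w|^2$ are summed over $i$. The graph $\Gamma_w$ is a current with no boundary over the domain: this is proved in [DS2] for finite-dimensional targets, and follows in general by taking finite-rank projections.

The extension statement below is known [BDG]. Our proof uses an idea of Kovalev [Ko].

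**Lemma 1.2.** *There is a map $\Psi:\mathcal A_Q(H)^2\times[0,1]\to\mathcal A_Q(H)$ with $\Psi(X,Y,0)=X$ and $\Psi(X,Y,1)=Y$, which is $C(Q)$-Lipschitz in $(X,Y)$ and $C(Q)\mathcal G(X,Y)$-Lipschitz in the last variable. Lipschitz maps from subsets of $\mathbb R^m$ to $\mathcal A_Q(H)$ extend to $\mathbb R^m$, with the Lipschitz constant multiplied by $C(m,Q)$.*

**Proof:** On $H^{2Q}$ consider the convex function $\Phi(z)=\sum_{i<j}|z_i-z_j|$ and its resolvent $R_s=(I+s\partial\Phi)^{-1}$. The resolvent is nonexpansive, commutes with permutations, and is $C(Q)$-Lipschitz in $s$.

If $w=R_sz$, then $z_i-w_i=s\sum_{l\ne i}g_{il}$, where $g_{il}=-g_{li}$ is a subgradient of the norm at $w_i-w_l$. Subtract the equations for $i$ and $j$ and multiply by $w_i-w_j$. Monotonicity of the subdifferential gives
$$|z_i-z_j|\,|w_i-w_j|\ge|w_i-w_j|^2+2s|w_i-w_j|.$$
So $w_i=w_j$ whenever $|z_i-z_j|\le2s$.

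Write $R_s(X,Y)=(X_s,Y_s)$ and $d=\mathcal G(X,Y)$. We have shown that $X_d=Y_d$. Define $\Psi(X,Y,s)$ as $X_{2sd}$ for $s\le1/2$ and as $Y_{2(1-s)d}$ for $s\ge1/2$.

Using $\Psi$, Lipschitz maps extend from spheres to balls with a controlled constant. The extension statement follows by the construction on the skeleta of a Whitney decomposition [LS, Theorem 1.5]. $\Box$

### 1.3 A criterion for rectifiability

For $k\ge1$ put $\beta_\mu(x,r)^2=\inf_Lr^{-k-2}\int_{B_r(x)}\operatorname{dist}(y,L)^2d\mu$, where $L$ ranges over affine $k$-planes. We use two results of Edelen, Naber and Valtorta [ENV], valid in every Hilbert space.

1. Let $F\subset B_1$ be finite and $2\rho$-separated, with $\rho\le1$, and let $\mu=\rho^k\sum_{y\in F}\delta_y$. If $\int_0^2\beta_\mu(y,r)^2\frac{dr}r\le a$ on $F$, then $\mu(B_1)\le c_k(1+a)$.
2. Let $S$ be compact with $\mathcal H^k(S)<\infty$, and let $\mu=\mathcal H^k\llcorner S$. If $\int_0^1\beta_\mu(y,r)^2\frac{dr}r<\infty$ for $\mu$-a.e. $y$, then $S$ is $k$-rectifiable.

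**Lemma 1.3.** *For each $k\ge0$ there is $\epsilon_*>0$ with the following property. Let $S$ be totally bounded with $\operatorname{diam}S<r_0/2$. For $y\in S$, let $P(y,\cdot)\ge0$ satisfy $\int_0^{r_0}P(y,r)\frac{dr}r\le\epsilon_*$. Suppose that for all $x\in S$ and $r\le r_0$ there is a $k$-plane $L\ni x$ with*
$$\operatorname{dist}(y,L)^2\le r^2\big(P(x,r)+P(y,r)\big)\qquad\text{for all }y\in S\cap B_r(x).$$
*Then $S$ is a $k$-piece.*

**Proof:** If $k=0$, integrating over $|x-y|<r<2|x-y|$ shows that $S$ has at most one point.

Let $k\ge1$. Take a maximal $2\rho$-separated set $F\subset S$ and put $\mu_\rho=\rho^k\sum_F\delta_y$. Let $D<\infty$ be the supremum of $R^{-k}\mu_\rho(B_R(x))$ over $x\in F$ and $\rho\le R\le r_0/2$. For the restriction $\nu$ of $\mu_\rho$ to such a ball, the hypothesis gives
$$\int\!\!\int_0^{2R}\beta_\nu(x,r)^2\frac{dr}r\,d\nu(x)\le2D\epsilon_*\,\nu(H).\tag{1.4}$$
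So the inner integral is at most $4D\epsilon_*$ on a set carrying half of $\nu$. Applying result 1 to that set gives $D\le2c_k(1+4D\epsilon_*)$. For small $\epsilon_*$ we get $D\le4c_k$, which is the covering bound.

A weak limit $\mu$ of the measures $\mu_\rho$ satisfies $\mu\ge c\,\mathcal H^k\llcorner\overline S$. The numbers $\beta$, when defined with a continuous cutoff, converge uniformly in $x$ for each fixed $r$. So (1.4) and Fatou's lemma give the hypothesis of result 2 for $\overline S$. $\Box$

## 2. Approximation over a minimal surface

We approximate $T$ by a multiple-valued graph over a smooth minimal surface, with errors that are superlinear in the distance from that surface. We then study the average of the graph and its average-free part.

### 2.1 The setting

Fix a small constant $\epsilon_1=\epsilon_1(m)$. A set $M$ is *admissible* in a ball $B$ of radius $r$ if $M\cap B$ is a connected, relatively closed, smooth minimal $m$-submanifold of $B$ (possibly empty) whose second fundamental form satisfies
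$$r|A|+r^2|\nabla A|\le\epsilon_1 .$$
Then $M\cap B$ is a graph of slope at most $C\epsilon_1$ over a convex subset of each of its tangent planes. Also, $M$ is admissible in every ball contained in $B$.

Hölder norms of $H$-valued maps are suprema of the Hölder norms of their components. So Schauder estimates for equations with scalar principal part hold with constants independent of $H$. In particular, for $r=1$ we have $|\nabla^jA|\le C_j\delta^{-j}$ at distance $\delta$ from $\partial B$.

In this section we assume:

**(H)** $\ 0\in\operatorname{spt}T$, $M$ is admissible in $B_1$, $0<\delta\le\frac1{20}$, $\varepsilon>0$, and $\int_{B_1}\operatorname{dist}(z,M)^2d\|T\|\le\varepsilon\le\delta^{C_0}$.

The letter $\gamma$ denotes a positive exponent which may decrease from line to line. The constant $C_0$ is chosen last, so large that factors $C\delta^{-C}$ are absorbed by decreasing $\gamma$.

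Put $M_\rho=M\cap B_\rho$, $\kappa=\sup_{M_1}|A|$ and $|U|=\mathcal H^m(U)$. By (1.2), the support of $T$ in $B_{1-\delta/10}$ lies within $h=C\varepsilon^{1/(m+2)}$ of $M$. Let $p$ be the nearest point projection onto $M$. For $U\subset M_{1-\delta/5}$, let $p^{-1}U$ be the set of points $\xi+\nu$ with $\xi\in U$, $\nu$ normal and $|\nu|\le\delta/10$. Put
$$n=z-p(z),\qquad\tau=|\vec T-\vec M\circ p|.$$

We have $Dp=(I-A_n)^{-1}\Pi$, where $\Pi$ projects onto $T_{p(z)}M$ and $A_n$ is the shape operator. Since $\operatorname{tr}A_n=0$, the signed Jacobian $J$ of $p$ along $T$ satisfies
$$1-J=\tfrac12\tau^2+O(|n|^2).\tag{2.1}$$
By the constancy theorem, $p_\sharp(J\|T\|)=Q\mathcal H^m$ on $M_{1-\delta/5}$ for an integer $Q$. We orient $M$ so that $Q\ge0$. Then
$$\mathbf e(T,U):=\|T\|(p^{-1}U)-Q|U|=\int_{p^{-1}U}(1-J)\,d\|T\|.\tag{2.2}$$

For a $Q$-valued normal section $w$ on $U$, let $\mathcal E(w)=\int_U|\nabla w|^2-|A_w|^2$, where $\nabla$ is the normal connection. If $|w|+|\nabla w|\le L\le1$, minimality of $M$ gives
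$$\mathbf e(\Gamma_w,U)=\tfrac12\mathcal E(w)+O\Big(L\int_U|w|^2+|\nabla w|^2\Big).\tag{2.3}$$

### 2.2 The Lipschitz approximation

Write $M'=M_{1-\delta/2}$. The next result is a version of Almgren's strong approximation [Al, DS1]. Its proof combines the Jerrard–Soner estimate with the truncation method of Lewis [Le].

**Proposition 2.1.** *Under (H) we have $1\le Q\le C$. There are a Lipschitz $Q$-valued normal section $v$ on $M'$ and a Borel set $K\subset M'$, with complement $K'$, such that the following hold.*

*(a) $|v|+|\nabla v|\le\varepsilon^\gamma$, and*
$$\int_{M'}(|v|^2+|\nabla v|^2)+\int_{p^{-1}M'}\tau^2d\|T\|\le C\delta^{-2}\varepsilon.$$

*(b) Over $K$ we have $T=\Gamma_v$ and $\tau\le\varepsilon^\gamma$. Moreover $|K'|+\|T\|(p^{-1}K')\le\varepsilon^\gamma$, and*
$$\int_{K'}(|v|^2+|\nabla v|^2)+\int_{p^{-1}K'}(|n|^2+\tau^2)\,d\|T\|\le\varepsilon^{1+\gamma}.$$

*(c) If $w$ is a Lipschitz $Q$-valued normal section with $w=v$ on $\partial M'$ and $|w|+|\nabla w|\le L\le\delta/10$, then*
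$$\mathcal E(v)\le\mathcal E(w)+\varepsilon^{1+\gamma}+CL\int_{M'}(|w|^2+|\nabla w|^2).$$

**Proof:** *Step 1: the tilt.* Let $0\le\phi\le1$ equal $1$ on $M_{1-\delta/3}$ and vanish outside $M_{1-\delta/4}$, with $|\nabla\phi|\le C/\delta$. Put $f(z)=z-\phi(p(z))^2n$.

Let $e_i$ be an orthonormal basis of the tangent plane of $T$, and let $\tau_0^2=\sum|e_i-\Pi e_i|^2$. Since $\operatorname{tr}A_n=0$, we have $|\sum\langle A_n\Pi e_i,\Pi e_i\rangle|\le Ch\tau_0^2$. The formula for $Dp$ then gives
$$\sum|Df\,e_i|^2\le m-\tfrac12\phi^2\tau_0^2+C\delta^{-1}\phi\tau_0|n|+C\delta^{-2}|n|^2\le m+C\delta^{-2}|n|^2.$$
So the Jacobian of $f$ along $T$ is at most $1+C\delta^{-2}|n|^2$.

Over $M_{1-\delta/3}$, the current $f_\sharp T$ equals $Q[M]$. Comparing $T$ with $f_\sharp T$ gives $\mathbf e(T,M_{1-\delta/3})\le C\delta^{-2}\varepsilon$. By (1.2) this forces $Q\ge1$. By (2.1) it gives $\int\tau^2d\|T\|\le C\delta^{-2}\varepsilon$ over $M_{1-\delta/3}$. The mass bound gives $Q\le C$.

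*Step 2: truncation.* Put $c=1/(10m)$, so that $h\le\varepsilon^{4c}$. Fix $\rho\in[1-\frac\delta2,1-\frac\delta3]$ and $s\in[\varepsilon^{2c},\varepsilon^c]$. Let $\nu$ be the restriction of $p_\sharp(\tau\|T\|)$ to $M_\rho$, and define
$$K=\{\xi\in M_\rho:\ \nu(B_r(\xi))\le sr^m\text{ for all }r>0\}.$$
By (2.1) and (2.2), on $M_\rho$ we have
$$p_\sharp\|T\|\le(1+Ch^2)\big(Q\mathcal H^m+p_\sharp(\tfrac12\tau^2\|T\|)\big)\le(1+Ch^2)(Q\mathcal H^m+\nu).\tag{2.4}$$
Hence $\nu\le4Q\theta\,\mathcal H^m+2p_\sharp(\tau\mathbf 1_{\{\tau>\theta\}}\|T\|)$ for all small $\theta$. Take $\theta=s/C$. The maximal inequality gives
$$|M_\rho\setminus K|\le\frac Cs\int_{p^{-1}M_\rho\cap\{\tau>s/C\}}\tau\,d\|T\|.\tag{2.5}$$

On $K$ we have $\nu\le Cs\mathcal H^m$ and $p_\sharp\|T\|\le(Q+Cs)\mathcal H^m$. By the area formula, for a.e. $\xi\in K$ the slice $T_\xi$ of $T$ by $p$ has mass less than $Q+1$ and total weight $Q$. So $T_\xi=\sum_{i=1}^Q\delta_{\xi+v_i(\xi)}$, and $\tau\le Cs$ at these points. The part of $T$ where $J=0$ lies over a null set, so it has no mass over $K$.

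Let $\psi:H\to\mathbb R$ be $1$-Lipschitz and put $\Phi(\xi)=T_\xi(\psi\circ n)$. Along $T$ we have $|Dn|\le C(\tau+h)$. Since $T$ has no boundary over $M_\rho$, the function $\Phi$ is of bounded variation, with $|D\Phi|\le C(\nu+h\mathcal H^m)$. The pointwise maximal estimate for BV functions shows that $\Phi$ is $Cs$-Lipschitz on $K$, outside a null set. Using a countable dense family of functions $\psi$ and Kantorovich duality, we find that $v$ is $Cs$-Lipschitz on $K$, outside a null set.

Extend $v$ by Lemma 1.2, retract each sheet onto the ball of radius $h$, and project onto the normal spaces. We obtain a section $v$ on $M_\rho$ with $|v|\le Ch$, $|\nabla v|\le Cs$, and $T=\Gamma_v$ over $K$.

*Step 3: comparison.* Put $\ell=\varepsilon^c$. By (2.4), (2.5) and Step 1, $T-\Gamma_v$ has mass at most $C\delta^{-2}\varepsilon s^{-2}$ over $M_\rho$. So for some $\rho'\in(\rho-\ell,\rho)$, its slice over $\partial M_{\rho'}$ is a cycle of mass at most $\varepsilon^{1-6c}$. By the isoperimetric inequality, this cycle bounds a current of mass at most $\varepsilon^{1+c}$.

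Hence, for every Lipschitz section $w$ with $|w|\le\delta/10$ that equals $v$ outside $M_{\rho-\ell}$,
$$\mathbf e(T,M_{\rho'})\le\mathbf e(\Gamma_w,M_{\rho'})+\varepsilon^{1+c}.\tag{2.6}$$

*Step 4: higher integrability.* Take $w=v$ in (2.6). The parts over $K$ cancel. By (2.1), (2.3) and (2.4),
$$\int_{p^{-1}(M_{\rho-\ell}\setminus K)}\tau^2d\|T\|\le Cs^2|M_\rho\setminus K|+C\varepsilon^{1+c}.\tag{2.7}$$
Let $F(\rho,s)$ be the integral of $\tau^2$ over $p^{-1}M_\rho\cap\{\tau>s\}$. Fix one large constant $C$. Insert (2.5) in (2.7), and split the integral at $\tau=2Cs$. This gives
$$F(\rho-\ell,2Cs)\le C^2\big[F(\rho,s/C)-F(\rho,2Cs)\big]+\tfrac12F(\rho,2Cs)+C\varepsilon^{1+c}.$$
Since $F$ increases with $\rho$, it follows that
$$F(\rho-\ell,2Cs)\le\frac{C^2}{C^2+1/2}\,F(\rho,s/C)+\varepsilon^{1+c}.$$
Start from $\rho=1-\delta/3$ and $s=\varepsilon^{2c}$. We can iterate a number of times comparable to $\log(1/\varepsilon)$, and the total loss of radius is much smaller than $\delta$. The result is $F(1-2\delta/5,\varepsilon^c/C)\le\varepsilon^{1+\gamma}$.

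Finally, perform Step 2 with $\rho=1-2\delta/5$ and $s=\varepsilon^c$. By (2.5), $s^2|M_\rho\setminus K|\le\varepsilon^{1+\gamma}$. Together with (2.4) and (2.7) this gives (b). Then (a) follows from Step 1, because $|\nabla v|\le C\tau$ on $K$. We also get $\mathbf e(\Gamma_v,M_{\rho'})\le\mathbf e(T,M_{\rho'})+\varepsilon^{1+\gamma}$, so (c) follows from (2.6) and (2.3). $\Box$

### 2.3 The average

Let $\bar v$ be the average of the sheets of $v$, and let $u=v-\bar v$. Then $\mathcal E(v)=Q\mathcal E(\bar v)+\mathcal E(u)$. So in (c) we may vary $\bar v$ alone, or vary $u$ alone among sections with zero average.

The next proof follows the method of [BDF].

**Proposition 2.2.** *Under (H) there is a normal section $\varphi$ on $M_{1-3\delta/4}$ whose graph is minimal, and such that*
$$\|\varphi\|_{C^3}\le C\delta^{-C}\sqrt\varepsilon,\qquad\int|\bar v-\varphi|^2\le\varepsilon^{1+\gamma}.$$

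**Proof:** Let $\mathcal L$ be the Jacobi operator, and let $\mathcal E(\cdot,\cdot)$ be its bilinear form, which is coercive on $H^1_0$. In a trivialization of the normal bundle, $\mathcal L$ is the scalar Laplacian of $M$ plus lower order terms of size $C\epsilon_1$. So the Dirichlet problem $\mathcal L\phi=f$ with zero boundary values is solvable on $M'$ and on $M_{1-3\delta/4}$. We have $\|\phi\|_{C^1}\le C\|f\|_\infty$ and $\|\phi\|_{C^{3,1/2}}\le C\delta^{-C}\|f\|_{C^{1,1/2}}$.

Apply (c) to $w=v\pm\varepsilon^{(1+\gamma)/2}\phi$, where $\|\phi\|_{C^1}\le1$. This gives
$$|\mathcal E(\bar v,\phi)|\le\varepsilon^{1/2+\gamma}\|\phi\|_{C^1}\qquad\text{whenever }\phi=0\text{ on }\partial M'.$$
Let $\varphi_0$ solve $\mathcal L\varphi_0=0$ with $\psi:=\bar v-\varphi_0\in H^1_0(M')$. Then $\|\varphi_0\|_{H^1}+\|\psi\|_{H^1}\le C\delta^{-1}\sqrt\varepsilon$.

Take for $\phi$ the solution with $f=\psi/|\psi|$. We obtain $\|\psi\|_{L^1}=|\mathcal E(\bar v,\phi)|\le\varepsilon^{1/2+\gamma}$. The Gagliardo–Nirenberg inequality for $|\psi|$ then gives $\|\psi\|_{L^2}^2\le\varepsilon^{1+\gamma}$.

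Interior estimates give $\|\varphi_0\|_{C^{3,1/2}}\le C\delta^{-C}\sqrt\varepsilon$ on $M_{1-3\delta/4}$. The minimal surface equation for a normal section has the form $\mathcal L\varphi=\mathcal R(\varphi)$, where $\mathcal R:C^{3,1/2}\to C^{1,1/2}$ is smooth and vanishes to second order at $0$, with bounds $C\delta^{-C}$. The contraction principle gives a solution with $\|\varphi-\varphi_0\|_{C^{3,1/2}}\le C\delta^{-C}\varepsilon$. $\Box$

### 2.4 No invariance in $m-1$ directions

For $e\in H$, let $\nabla_e$ be the derivative along the component of $e$ tangent to $M$. For $y\in H$ and $N\in\mathbb R$, put
$$\Delta(y,N)=\frac1\varepsilon\int_{K\cap M_{1/4}}|\nabla_{\xi-y}u-Nu|^2 .$$
This measures how far $u$ is from being homogeneous of degree $N$ about $y$.

**Proposition 2.3.** *For every $\Lambda_1$ there is $c>0$ with the following property. Assume (H) with $\delta=\frac1{20}$ and $\varepsilon,\kappa\le c$. Assume also that $\int_{M_{1/8}}|u|^2\ge\varepsilon/\Lambda_1$, and that $\Delta(0,N_0)\le c$ for some $N_0\in[1-c,\Lambda_1]$. Then there is an $(m-2)$-dimensional subspace $L$ such that, for all $y,N,N'$,*
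$$c\operatorname{dist}(y,L)^2\le\Delta(0,N)+\Delta(y,N')+\int_{B_{1/4}}|y^\perp|^2d\|T\|.$$

**Proof:** On $H\oplus\mathbb R$ consider the quadratic form
$$q(e,\lambda)=\frac1\varepsilon\int_{K\cap M_{1/4}}|\nabla_eu+\lambda u|^2+\int_{B_{1/4}}|e^\perp|^2d\|T\|.$$
The right side of the claimed inequality is at least $\frac12q(y,N'-N)$. So it suffices to show that $q$ is not small on the whole unit sphere of an $(m-1)$-dimensional subspace.

Suppose this fails along a sequence with $c\to0$ and $N_0\to N\ge1$. Use graph coordinates $x$ on $M$ and trivialize the normal bundle, so that the metric and the connection converge uniformly to the flat ones. The maps $u_k=u/\sqrt\varepsilon$ have bounded $H^1$ norms, and by (b) the set $K'$ can be ignored. The second term of $q$ forces the vectors $e$ to become tangent.

So there is an $(m-1)$-dimensional subspace $Y\subset\mathbb R^m\oplus\mathbb R$ such that, in $L^2(B_{1/5})$,
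$$x\cdot Du_k-Nu_k\to0,\qquad\partial_eu_k+\lambda u_k\to0\quad\text{for }(e,\lambda)\in Y.$$
A subsequence of $|u_k|$ converges in $L^2$ to a nonzero function $f$. It is homogeneous of degree $N$ and satisfies $\partial_ef=-\lambda f$. Comparing degrees gives $\lambda=0$. We may therefore assume $Y=\{x_1=0\}\subset\mathbb R^m$.

*The model.* Work on a cube $(-a,a)^m\subset B_{1/5}$, and write $x=(x_1,x')$. By the Fubini and Poincaré inequalities, $u_k$ is asymptotic in $L^2$ to its restriction $g_k(x_1)$ to a suitable line. We can choose the line so that $g_k$ is bounded in $H^1$ and $x_1g_k'-Ng_k\to0$ in $L^2$.

Integrating this relation, we get $\mathcal G(u_k,U_k)\to0$ in $L^2$, where
$$U_k=|x_1|^NX_k^\pm\qquad\text{for }\pm x_1\ge0 .$$
The $Q$-points $X_k^\pm$ have zero average, and $b_k=|X_k^+|^2+|X_k^-|^2$ is bounded above and away from $0$. Since $x_1\partial_1u_k-Nu_k\to0$, on every concentric cube we have
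$$\int|Du_k|^2\ge\int|DU_k|^2-o(1).$$

*The competitor.* The energy of $U_k$ on a segment $|x_1|\le\ell$ is $\frac{N^2}{2N-1}\ell^{2N-1}b_k\ge\ell^{2N-1}b_k$. Because the averages vanish, the mean of $\sum_i|X^+_{k,i}-X^-_{k,\sigma(i)}|^2$ over all permutations $\sigma$ equals $b_k$. So for some matching, linear interpolation between the endpoint values has energy at most $\frac12\ell^{2N-1}b_k$.

Make this replacement with $\ell(x')=\vartheta(a/2-|x'|)_+$. The derivatives in $x'$ add at most $C\vartheta^2\ell^{2N-1}b_k$ on each segment. For a small fixed $\vartheta$, we obtain uniformly Lipschitz maps $W_k$ that equal $U_k$ outside $(-a/2,a/2)^m$. Their energy is smaller than that of $U_k$ by a fixed amount $c_0>0$.

Given a small $\theta>0$, choose a cubical shell of width $\theta$ around this smaller cube on which $\int|Du_k|^2\le C\theta$. Join $W_k$ to $u_k$ across the shell by $\Psi(W_k,u_k,\phi)$, where $\phi$ is a cutoff function, and subtract the average. By Lemma 1.2, the energy in the shell is at most $C\theta+o(1)$.

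The new map has energy at most that of $u_k$ minus $c_0-C\theta-o(1)$. After multiplication by $\sqrt\varepsilon$, its supremum and its Lipschitz constant tend to $0$. For small $\theta$ this contradicts (c). $\Box$

## 3. Conical points

We construct a monotone quantity near a conical point, and use it to control the points of at least the same density.

### 3.1 A truncated frequency

Fix $x_0\in\operatorname{spt}T$ and put $\Theta_0=\Theta(x_0)$. In this subsection constants may also depend on $\Theta_0$, but the exponents $\gamma$ and $c$ do not. For a point $y$ with $\Theta(y)\ge\Theta_0$, define
$$W(t)=\int\zeta\,d\mu_{y,t}-\Theta_0\int_{\mathbb R^m}\zeta .$$
Then $W\ge0$, $W'=V$ and $V(t)\le CW(t+1)$.

Let $\pi$ be an optimal plane for $E(t)=E(y,t)$, and let $n(z)$ be the component of $z$ normal to $\pi$. Put
$$\mathcal B=-\int\chi\,n\cdot z^\perp d\mu_{y,t}.$$
The function $E$ is locally Lipschitz. By (1.1), for a.e. $t$,
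$$E'=2\mathcal B+4\int(1-|z|^2)_+|n|^2|z^\perp|^2d\mu_{y,t},\qquad\text{hence}\quad|E'|\le C\sqrt V.\tag{3.1}$$

We will use a remark on planes. Suppose (H) holds with $M$ a plane. Suppose also that the $L^2(\|T\|)$ distance from a second affine plane, on a fixed smaller ball about $0$, is at most $C\sqrt\varepsilon$. Since $Q\ge1$, the same holds for the $L^2$ distance of $M$ from the second plane. So the two planes are $C\sqrt\varepsilon$-close.

Let $w_0>0$ be small. Call $t$ *good* if $E(t)>0$, $E(t+2)\le e^4E(t)$ and $W(t+1)\le w_0$.

**Lemma 3.1.** *For a.e. good $t$,*
$$|E'-2\mathcal B|+|\mathcal B-2W|\le CE^{1+\gamma},\qquad\Big|\frac{E'}E-\frac{4W}E\Big|\le Cw_0^{\gamma/4}.$$

**Proof:** The first inequality is trivial unless $E$ is small. In that case the remark on planes gives $\int_{B_2}|n|^2d\mu_{y,t}\le CE$. So Proposition 2.1 applies in $B_2$ with $M=\pi$. In $B_1$ it gives $\int\tau^2\le CE$, $\int\tau^4\le CE^{1+\gamma}$ and $|n|\le CE^\gamma$. Since $|z^\perp|\le C\tau+|n|$, (3.1) gives the bound on $E'-2\mathcal B$.

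Here $1-J=\tau^2/2$ and $\zeta(z)-\zeta(p(z))=-\frac12\chi|n|^2+O(|n|^4)$. Therefore
$$\int\zeta\,d\mu_{y,t}-Q\int_\pi\zeta=\frac12\int(\zeta\tau^2-\chi|n|^2)\,d\mu_{y,t}+O(E^{1+\gamma}).$$
Thus $|Q-\Theta_0|\le C(E+w_0)$. If $E$ and $w_0$ are small, this forces $Q=\Theta_0$, and the left side is $W$.

Stationarity with the field $\zeta n$ gives $\int\zeta\tau_0^2=\int\chi|n|^2+\mathcal B$, where $\tau_0$ is as in Step 1 of Proposition 2.1. Since $\tau_0^2=\tau^2+O(\tau^4)$, the first inequality follows.

The second inequality follows from the first if $E\le w_0^{1/4}$, and from (3.1) otherwise. $\Box$

Fix $c\in(0,1)$ with $(1-c)\gamma\ge3c$, and define
$$\mathcal N=\max\Big\{\frac WE,\ W^c\Big\}+W^c .$$

**Proposition 3.2.** *Let $w_0$ be small. For a.e. good $t$ with $W\le E$, there is $\lambda\in\mathbb R$ such that*
$$\int\chi|z^\perp+\lambda n|^2d\mu_{y,t}\le c^{-1}E\,\mathcal N'.$$
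*Moreover, either $\lambda=0$, or $\lambda^2\le V/E$ and $E^\gamma\le\mathcal N'$. In particular $\mathcal N'\ge0$.*

**Proof:** Almost everywhere on the set where $W/E\le W^c$, either $W=V=0$, or
$$\mathcal N'=2cW^{c-1}V\ge cV/E .$$
There we take $\lambda=0$.

Suppose now that $W/E>W^c$. Then $E^\gamma\le W^{3c}$, so Lemma 3.1 gives $W\le\mathcal B\le3W$. By the Cauchy–Schwarz inequality,
$$V\ge\frac{\mathcal B^2}E\ge\frac{W^2}E\ge W^{1+c}.$$
Hence $(W^c)'\ge cW^{2c}\ge c\,w_0^{-c}E^\gamma$. On the other hand, Lemma 3.1 gives
$$\Big(\frac WE\Big)'=\frac VE-\frac{WE'}{E^2}=\frac VE-\frac{\mathcal B^2}{E^2}+O(E^\gamma).$$
For small $w_0$, the term $(W^c)'$ absorbs the error, and
$$\mathcal N'\ge\frac VE-\frac{\mathcal B^2}{E^2}+E^\gamma .$$
With $\lambda=\mathcal B/E$, the integral in the statement equals $V-\mathcal B^2/E$. $\Box$

**Corollary 3.3.** *Let $x_0$ be conical and let $\eta>0$ be small. There are $t_0$ and a neighbourhood $U$ of $x_0$ such that, for every $y\in U$ with $\Theta(y)\ge\Theta_0$, all $t\le t_0+2$ are good and*
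$$|E'|\le E,\qquad W\le\eta E,\qquad V\le\eta E,\qquad\int_{-\infty}^{t_0}(\mathcal N'+V)\,dt\le\eta .$$

**Proof:** Take $\eta'\ll\eta$, and then $w_0$ small in terms of $\eta'$. Since $x_0$ is conical, $E(x_0,t)e^{-\eta't}$ is unbounded as $t\to-\infty$. So there are arbitrarily negative $t_1$ with
$$E(x_0,t)\le e^{\eta'(t-t_1)}E(x_0,t_1)\qquad\text{for }t_1\le t\le t_1+3.$$
Choose one with $W(x_0,t_1+3)\le w_0/2$. All $t$ near $t_1$ are good, so Lemma 3.1 gives $\mathcal N(x_0,t_1)\le\eta'$. By continuity, for $y$ near $x_0$ we have $\mathcal N(t_1)\le2\eta'$, $W(t_1+2)\le w_0$, and $E\le2E(t_1)$ on $[t_1,t_1+2]$.

Let $(t_*,t_1]$ be the largest interval of good points with $W\le E$. On it $\mathcal N\le2\eta'$ by Proposition 3.2, and so $|E'|\le E$ by Lemma 3.1. If $t_*$ were finite, we would have $E(t_*)>0$, $E(t_*+2)\le2e^2E(t_*)$ and $W(t_*)\le2\eta'E(t_*)$. The interval could then be extended. So $t_*=-\infty$.

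Finally $V(t)\le CW(t+1)\le C\eta'E(t)$ for $t\le t_1-1$. Take $t_0=t_1-3$. $\Box$

### 3.2 Distance from $(m-2)$-planes

Let $S=U\cap\{\Theta\ge\Theta_0\}$. For $y\in S$ put $P(y,t)=\mathcal N'(y,t)+V(y,t)$. On the null set of $t$ where Proposition 3.2 does not apply, put $P=+\infty$.

**Proposition 3.4.** *Let $\eta$ be smaller than a constant depending on $m$ and $\Lambda$. For all $x\in S$ and $t\le t_0$ there is an $(m-2)$-plane $L\ni x$ with*
$$\operatorname{dist}(y,L)^2\le Ce^{2t}\big(P(x,t)+P(y,t)\big)\qquad\text{for all }y\in S\cap B_{e^t/10}(x).\tag{3.2}$$
*The constant $C$ depends only on $m$ and $\Lambda$.*

**Proof:** Rescale so that $x=0$ and $t=0$. Let $\epsilon_0$ be a small constant. If $E=E(0,0)\ge\epsilon_0$, use Lemma 1.1 and (1.3).

If $E<\epsilon_0$, then (H) holds with $\delta=\frac1{20}$, $\varepsilon=CE$, and $M$ the optimal plane. We check the hypotheses of Proposition 2.3.

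Let $\pi'$ be the tangent plane over $0$ to the graph of the section $\varphi$ of Proposition 2.2. For $\theta\le1/20$,
$$\theta^{-m-2}\int_{B_{2\theta}}\operatorname{dist}(z,\pi')^2d\|T\|\le C\theta^2\varepsilon+C\theta^{-m-2}\Big(\int_{M_{1/8}}|u|^2+\varepsilon^{1+\gamma}\Big).$$
By (1.2), the left side is at least a constant times $E(0,\log\theta)$. Also $E(0,\log\theta)\ge\theta E$, because $|E'|\le E$. Fixing $\theta$ small, we get $\int_{M_{1/8}}|u|^2\ge\varepsilon/C$.

Now let $y\in S\cap B_{1/10}$. By (1.2) and the doubling of $E$ at both points, $E(y,0)$ is comparable to $E$. The optimal affine plane at $y$ is then $C\sqrt\varepsilon$-close to $M$. Let $n_y(z)$ be the displacement of $z$ from that plane.

At a point $z=\xi+v_i(\xi)$ with $\xi\in K\cap M_{1/4}$, consider the linear map $\Xi e=e-p(e)-\nabla_ev_i$. It has norm at most $2$ and vanishes on the tangent plane of $T$. We have
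$$\Xi\big((z-y)^\perp\big)=v_i-\nabla_{\xi-y}v_i+b_1,\qquad\Xi\big(n_y(z)\big)=v_i+b_2+O\big(\sqrt\varepsilon\,(|v_i|+|\nabla v_i|)\big),$$
where $b_1,b_2$ do not depend on $i$. Subtracting the average over $i$ gives, for every $\lambda$,
$$\Delta(y,1+\lambda)\le\frac C\varepsilon\int\chi(z-y)\,\big|(z-y)^\perp+\lambda n_y(z)\big|^2d\|T\|+C\lambda^2\varepsilon .$$
With $y=0$ and $\lambda=0$, this gives $\Delta(0,1)\le C\eta$. So Proposition 2.3 applies.

With the $\lambda$ of Proposition 3.2, it gives $\Delta(y,1+\lambda)\le CP(y,0)$. Indeed, either $\lambda=0$, or $|\lambda|\le1$ and $\varepsilon\le CP(y,0)$. Now (3.2) follows from Proposition 2.3 and (1.3). $\Box$

## 4. Points with power decay

At a point that is not conical, $T$ may be much closer to a curved minimal surface than to any plane. We therefore replace planes by admissible surfaces.

### 4.1 The distance from minimal surfaces

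For $y\in\operatorname{spt}T$, put $\omega_y(z)=\max\{\frac12,\ |(z-y)^\top|^2/|z-y|^2\}$, and define
$$G(y,r)=\inf_M\int\chi\Big(\frac{z-y}r\Big)\,\omega_y\operatorname{dist}(z,M)^2\,d\|T\|.$$
The infimum is over all $M$ admissible in $B_r(y)$. The function $G$ is nondecreasing in $r$, and $G(y,r)\le r^{m+2}E(y,\log r)$.

If $G(y,r)=0$, then $y$ is regular. Indeed, Proposition 2.1 shows that a minimizing sequence converges to $\operatorname{spt}T$ near $y$ in the Hausdorff sense. The surfaces are then graphs over one plane, and by interpolation they converge in $C^2$ to a minimal graph. The constancy theorem concludes.

Now assume (H). Let $y\in\operatorname{spt}T$ and $r\ge\delta$, with $B_r(y)\subset B_{1-\delta}$. On $M$ put
$$\rho=|\xi-p(y)|,\qquad Z=\rho\nabla\rho,\qquad\omega=|\nabla\rho|^2 .$$
Below, $\chi$ and $\zeta$ are evaluated at $(\xi-p(y))/r$, and primes denote derivatives in $t=\log r$. Define
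$$\mathsf H=r^{-m}\!\int_M\chi\omega|u|^2,\qquad\mathsf D=r^{2-m}\!\int_M\zeta|\nabla u|^2,$$
$$\mathsf B=r^{-m}\!\int_M\chi\langle u,\nabla_Zu\rangle,\qquad\mathsf R=r^{-m}\!\int_M\frac\chi\omega|\nabla_Zu|^2 .$$

**Lemma 4.1.** *We have $|G(y,r)-r^m\mathsf H|\le\varepsilon^{1+\gamma}$.*

**Proof:** By Sobolev's inequality for $|v|$, a set whose measure is at most a positive power of $\varepsilon$ contributes at most $\varepsilon^{1+\gamma}$ to $\int|v|^2$. So we may discard $K'$, the set $\{\rho\le\sqrt h\}$, and a layer of width $4\ell$ along $\{\rho=r\}$. Here $\ell$ is a small power of $\varepsilon$.

Over the rest of $K$, we have $\omega_y=\omega+O(\varepsilon^\gamma)$. The two cutoff functions differ by $O(\varepsilon^\gamma)$, and the Jacobian of $p$ is $1+O(\varepsilon^\gamma)$.

*Upper bound.* The graph of $\varphi$ is admissible in $B_r(y)$, because $r\le1-\delta$ and $\|\varphi\|_{C^3}\le\varepsilon^\gamma\ll\delta$. Moreover
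$$\sum_i|v_i-\varphi|^2=|u|^2+Q|\bar v-\varphi|^2.$$
By Propositions 2.1 and 2.2, $G\le r^m\mathsf H+\varepsilon^{1+\gamma}$.

*Lower bound.* Let $M''$ be admissible in $B_r(y)$. We may assume that its integral is at most $C\delta^{-2}\varepsilon$. By (1.2), the support of $T$ in $B_{r-2\ell}(y)$ lies within $\ell^2$ of $M''$. Since $Q\ge1$, the set $M\cap B_{r-3\ell}(y)$ lies within $2\ell^2$ of $M''$. The curvature bounds imply that the tangent planes of $M$ and $M''$ at nearby points differ by at most $C\ell/\delta$.

Let $n''$ be the displacement from $M''$, and let $z_i=\xi+v_i(\xi)$. Differentiating $n''$ along the segment from $z_i$ to $z_j$ gives $|n''(z_i)-n''(z_j)|\ge(1-\varepsilon^\gamma)|v_i-v_j|$. Hence
$$Q|u|^2=\sum_{i<j}|v_i-v_j|^2\le(1+C\varepsilon^\gamma)\,Q\sum_i|n''(z_i)|^2 .$$
Integrating gives the lower bound. $\Box$

**Lemma 4.2.** *Put $I=\mathsf D/\mathsf H$ and $N=\mathsf B/\mathsf H$. There is $\gamma>0$ such that, whenever $\mathsf H\ge\varepsilon^{1+\gamma}$,*
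$$I=N+O(\kappa^2+\varepsilon^\gamma),\qquad(\log\mathsf H)'=2I+O(\kappa^2+\varepsilon^\gamma),$$
$$I'=\frac2{r^m\mathsf H}\int_M\frac\chi\omega\,|\nabla_Zu-N\omega u|^2+O\big(\kappa^2(1+I)+\varepsilon^\gamma\big).$$
*The implied constants do not depend on $\delta$.*

**Proof:** The normal component of $\xi-p(y)$ is $O(\kappa\rho^2)$. Hence
$$\operatorname{div}Z=m,\qquad\omega=1+O(\kappa^2),\qquad\nabla(Z/\omega)=\mathrm{Id}+O(\kappa^2).$$
Since $\omega\,\partial_t\chi=-\nabla_Z\chi$, integration by parts gives
$$\mathsf H'=2\mathsf B+O(\kappa^2\mathsf H).$$

We now vary $u$ in two ways that preserve its zero average. The first variation is $u_s=(1+s\zeta)u$. The second pulls $u$ back along the flow of $X=\zeta Z/\omega$, using parallel transport in the normal bundle. In both cases, after a change of variables,
$$\mathcal E(u_s)=\mathcal E(u)+s\,\dot{\mathcal E}+O(s^2\delta^{-C}\varepsilon).$$
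Apply (c) with $|s|$ a small power of $\varepsilon$. We get $|\dot{\mathcal E}|\le\varepsilon^{1+\gamma}$.

For the first variation, $\nabla\zeta=-\chi Z/r^2$, so this reads
$$\mathsf D=\mathsf B+O(\kappa^2\mathsf H+\varepsilon^{1+\gamma}).$$
For the second,
$$\dot{\mathcal E}=\int\Big(2\sum_j\langle\nabla_{\nabla_jX}u,\nabla_ju\rangle-|\nabla u|^2\operatorname{div}X\Big)+O\Big(\kappa^2\int|X|\,|u|\,|\nabla u|\Big).$$
The error term comes from $|A_u|^2$ and from the curvature of the normal bundle, which is $O(\kappa^2)$ by the Ricci equation. Since $\nabla_{Z/\omega}\zeta=-\partial_t\zeta$, this reads
$$\mathsf D'=2\mathsf R+O\big(\kappa^2(\mathsf H+\mathsf D)+\varepsilon^{1+\gamma}\big).$$

Insert these three identities in $I'=\mathsf D'/\mathsf H-I\mathsf H'/\mathsf H$. The main term is $2(\mathsf R\mathsf H-\mathsf B^2)/\mathsf H^2$, which is the integral in the statement. Decreasing $\gamma$ absorbs the powers of $\varepsilon/\mathsf H$. $\Box$

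### 4.2 Finite order of contact

From now on $\gamma$ and the constants may depend on the exponent $\eta$ below.

**Proposition 4.3.** *Let $x$ be a singular point with $E(x,t)\le e^{\eta t}$ for all sufficiently negative $t$. There is $\sigma=2^{-i}\le1/100$ such that the numbers*
$$a_j=\log\frac{G(x,r_j)}{G(x,r_{j+1})},\qquad r_j=e^{-j\sigma},$$
*satisfy $0\le a_j\le2$ for large $j$. Moreover the series $\sum|a_{j+1}-a_j|$ converges, and $\lim a_j\ge(m+2)\sigma$.*

**Proof:** Write $G(r)=G(x,r)$. It is positive, because $x$ is singular.

*Step 1: curvature.* Let $M$ attain $G(r)$ up to a factor $2$, and rescale to $r=1$. Use Proposition 2.1 with $\delta$ a small power of $r$. It shows that, away from a layer of width $C\delta$, the surface $M$ lies within $Cr^\gamma$ of the support of $T$. So all of $M\cap B_1$ lies within $Cr^\gamma$ of a plane. Interpolating with $|\nabla A|\le\epsilon_1$ gives $\kappa\le Cr^\gamma$.

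*Step 2: one step.* Put $\varepsilon_j=C\sigma^{-2}r_j^{-m-2}G(r_j)$. We claim that if $\varepsilon_j\le(\sigma/4)^{C_0}$ and $a_j,a_{j+1}\le2$, then
$$a_{j+2}\le a_{j+1}+C\sigma r_j^\gamma+\varepsilon_j^\gamma,\tag{4.1}$$
where $C$ does not depend on $\sigma$.

Take $M$ as in Step 1 for $r=r_j$. Then (H) holds in the ball of radius $(1-\sigma/4)r_j$, with $\delta=\sigma/4$ and $\varepsilon=\varepsilon_j$. Let $t_1>t_2>t_3$ correspond to $r_{j+1},r_{j+2},r_{j+3}$, and put $g=\log(r^m\mathsf H)$.

By Lemma 4.1, $g(t_1)-g(t_2)=a_{j+1}+O(\varepsilon^\gamma)$, and $\mathsf H\ge\sigma^2\varepsilon/C$ on $[t_2,t_1]$. Let $t\in[t_3,t_2]$ be such that $g(t)\ge g(t_2)-4$. Then Lemma 4.2 applies on $[t,t_1]$. It gives
$$1+I(s)\le(1+C\kappa^2\sigma)\big(1+I(s+\sigma)\big)+C\varepsilon^\gamma\qquad\text{for }t\le s\le t_2 .$$
We also have $g'=m+2I+O(\kappa^2+\varepsilon^\gamma)$, and so $\int_{t_2}^{t_1}I\le2$. Integrating,
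$$g(t_2)-g(t)\le a_{j+1}+C\kappa^2\sigma+C\varepsilon^\gamma\le3 .$$
By continuity this holds down to $t=t_3$. Lemma 4.1 now gives (4.1).

*Step 3: a starting scale.* Let $C_1$ be a large integer. Choose a small $\sigma=2^{-i}$ and a very negative $t\in\sigma\mathbb Z$ with $G(e^t)\le\sigma^{C_1}$.

If $G(e^{t-2\sigma})\ge G(e^t)/e$, stop. Otherwise replace $t$ by $t-2\sigma$. After $C_1$ such moves, halve $\sigma$. The conditions $t\in\sigma\mathbb Z$ and $G(e^t)\le\sigma^{C_1}$ are preserved.

If the process never stopped, $t$ would stay bounded while $G(e^t)\to0$. Then $G$ would vanish at a positive radius, which is impossible. So we find $\sigma$ and $j_0$ with
$$G(r_{j_0})\le\sigma^{C_1},\qquad a_{j_0}+a_{j_0+1}\le1.$$

*Step 4: summation.* For $r\le r_{j_0}$ and a small $\theta=\theta(m,\eta)>0$,
$$r^{-m-2}G(r)\le\min\{r^{-m-2}\sigma^{C_1},\ r^\eta\}\le\sigma^{\theta C_1}r^{\eta/2}.$$
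So if $C_1$ is large, then $\varepsilon_j\le(\sigma/4)^{C_0}$ for all $j\ge j_0$, and $\sum_{j\ge j_0}\varepsilon_j^\gamma\le\frac12$. Also $\sum_{j\ge j_0}C\sigma r_j^\gamma\le Cr_{j_0}^\gamma\le\frac12$.

By induction, (4.1) holds and $a_j\le2$ for all $j\ge j_0$. The sequence $a_j$ is nonnegative and its positive increments are summable, so it has finite total variation. The bound on its limit follows from $G(r)\le r^{m+2}$. $\Box$

### 4.3 Distance from $(m-2)$-planes

For a point $y$ as in Proposition 4.3, define
$$P(y,t)=e^{\gamma t}+V(y,t)+\sum_{|j\sigma+t|\le1}|a_{j+1}(y)-a_j(y)|.$$
This function is integrable at $-\infty$.

Given $\eta,\sigma,t_0$ and $\theta>0$, let $S(\eta,\sigma,t_0,\theta)$ be the set of singular points satisfying the following conditions:

- $E\le e^{\eta t}$ for $t\le t_0+1$;
- $a_j\le2$ whenever $r_j\le e^{t_0+2}$, and the total variation of $(a_j)$ over these $j$ is at most $\theta$;
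- $\int_{-\infty}^{t_0}P\,dt\le\theta$.

**Proposition 4.4.** *If $\theta$ and $e^{t_0}$ are small in terms of $\eta$ and $\sigma$, then (3.2) holds for $S=S(\eta,\sigma,t_0,\theta)$ and all $t\le t_0$, with $C=C(m,\Lambda,\eta,\sigma)$.*

**Proof:** Constants may now depend on $\sigma$. Rescale so that $x=0$ and the radius $e^t$ becomes $1$. Let $M$ attain $G(0,2)$ up to a factor $2$. Then (H) holds with $\delta=\frac1{20}$ and $\varepsilon=CG(0,2)$, and $\varepsilon+\kappa\le Ce^{\gamma t}$.

Since $a_j\le2$, we have $G(0,\frac1{10})\ge\varepsilon/C$. Lemma 4.1 then gives $\int_{M_{1/8}}|u|^2\ge\varepsilon/C$.

Let $y\in S\cap B_{1/10}$. For $r\in[\frac12,\frac34]$, the quantities centred at $y$ satisfy $\mathsf H\ge\varepsilon/C$ and $I\le C$. Choose three consecutive intervals of the grid $(r_j)$ in this range. By Lemmas 4.1 and 4.2, the mean of $I$ on the $j$-th interval, with respect to $\log r$, is
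$$\tfrac12\big(a_j(y)/\sigma-m\big)+O(e^{\gamma t}).$$
Also, $I$ is nondecreasing up to an error $O(e^{\gamma t})$. So the values of $I$ on the middle interval lie between its means on the other two, up to that error.

Integrate the formula for $I'$ over the middle interval. At some radius in it we get
$$\int_{M_{1/4}}|\nabla_Zu-N_y\omega u|^2\le C\varepsilon\Big(e^{\gamma t}+\sum_{|j\sigma+t|\le1}|a_{j+1}(y)-a_j(y)|\Big),$$
where $N_y$ is the value of $N$ at that radius. Since $\lim a_j\ge(m+2)\sigma$,$$1-C(\theta+e^{\gamma t})\le N_y\le C.$$

Now $\omega=1+O(\kappa^2)$ and $|y-p(y)|\le h$. So $\Delta(y,N_y)\le CP(y,t)$. In the same way $\Delta(0,N_0)\le C(\theta+e^{\gamma t})$. Proposition 2.3 applies, and together with (1.3) it gives (3.2). $\Box$

## 5. The theorems and some applications

**Proof of Theorem B:** Choose $\eta$ in Corollary 3.3 so small that $C\int_{-\infty}^{t_0}P\,dt\le\epsilon_*$ in Proposition 3.4. This is possible because the constant in (3.2) does not depend on $\eta$. Shrink $U$ so that its diameter is less than $e^{t_0}/20$. Then Lemma 1.3 applies to $U\cap\{\Theta\ge\Theta_0\}$, with $k=m-2$ and $r=e^t/10$. $\Box$

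**Proof of Theorem A:** For each conical point $x$, choose the neighbourhood $U_x$ of Theorem B from a fixed countable base. Among the points that share a neighbourhood, select a sequence whose densities approach the infimum, and attain it if possible. The corresponding pieces cover all the conical points.

Every other singular point satisfies the hypothesis of Proposition 4.3 for some rational $\eta$. By that proposition it lies in a set $S(\eta,\sigma,t_0,\theta)$, with $\theta$ rational and as small as we wish, and $t_0$ an integer as negative as we wish. Cut these countably many sets into subsets of small diameter. By Proposition 4.4 and Lemma 1.3, each subset is an $(m-2)$-piece.

A subset of a piece is a piece, so the theorem follows. $\Box$

### Positive currents

**Corollary 5.1.** *Let $T$ be a positive integer rectifiable current of bidimension $(k,k)$ in a complex Hilbert space, with no boundary in $\Omega$. Outside a relatively closed $(2k-2)$-rectifiable set, $T$ is given in $\Omega$ by integration on a complex submanifold, with locally constant multiplicity.*

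**Proof:** The $k$-th power of the Kähler form vanishes on cycles, as one sees by taking finite-rank projections. By Wirtinger's inequality $T$ is minimizing. Its regular part has complex tangent spaces, and Theorem A applies. $\Box$

### Hilbert spheres

The next result covers the ambient spaces of the spherical Plateau problem, wherever they are locally isometric to a sphere.

**Corollary 5.2.** *Let $T$ be an integer rectifiable $m$-current that has no boundary and is locally mass-minimizing in an open subset of the unit sphere of $H$. Then its singular set there is $(m-2)$-rectifiable.*

**Proof:** Let $\widehat T$ be the cone over $T$, truncated to $\frac12<|z|<2$. Let $Z$ be a cycle supported in a small ball about an interior point of the cone. Almost every slice of $Z$ by a sphere $\{|z|=r\}$ is a cycle of small support. So the corresponding slice of $\widehat T+Z$ has at least the mass of the slice of $\widehat T$. By the coarea inequality, $\widehat T$ is minimizing in that ball.

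By Theorem A, the cone over $\operatorname{Sing}T$ is $(m-1)$-rectifiable. Almost every spherical slice of it is therefore $(m-2)$-rectifiable [AK2]. Each such slice is a dilate of $\operatorname{Sing}T$. $\Box$

## Loose ends

Three questions remain open in this approach.

1. In $\mathbb R^n$ the tangent cone is unique at $\mathcal H^{m-2}$-almost every point [DMS, KW]. Is the same true in a Hilbert space?
2. For $m=2$ we have proved that the singular set is countable. Is it discrete?
3. Does Theorem B extend to the other singular points, with $\{\Theta\ge\Theta(x)\}$ replaced by its singular part?
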